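\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\i{\mathrm{i}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\bpartial}{\overline\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}

\title[The planar Calder\'on problem with measurable coefficients]{The planar Calder\'on problem for elliptic operators with measurable coefficients}
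\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness in the planar Calder\'on problem for all real uniformly elliptic operators in divergence form with bounded measurable principal part, drifts in $L^{2p}$ and potential in $L^p$, $p>1$. Cauchy data on an arbitrary open part of the boundary determine the operator up to a quasiconformal change of variables and two positive multipliers. No smallness, sign or spectral condition is imposed. In particular, two frequencies determine a bounded measurable density and compressibility. We show that the map between solutions with equal Cauchy data is a local operator, and then use the argument principle to show that it is a multiplication.
\end{abstract}

\maketitle

\section{Introduction}

On a bounded Lipschitz domain $\Omega\subset\R^2$, consider the operator
$$
Lu=-\Div(A\nabla u+bu)+c\cdot\nabla u+qu
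$$
and its bilinear form
$$
a(u,v)=\int_\Omega\big(A\nabla u\cdot\nabla v+u\,b\cdot\nabla v+v\,c\cdot\nabla u+quv\big)\,dx.
$$
We call $L$ \emph{admissible} if its coefficients are real and, for some $p>1$ and $c_0>0$,
$$
A\in L^\infty(\Omega),\qquad A\xi\cdot\xi\geq c_0|\xi|^2,\qquad b,c\in L^{2p}(\Omega),\qquad q\in L^p(\Omega).
$$
The matrix $A$ need not be symmetric.

Let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. Write $H^1_\Gamma(\Omega)$ for the closure of $C_c^\infty(\Omega\cup\Gamma)$ in $H^1(\Omega)$. If $u\in H^1_\Gamma(\Omega)$ and $Lu=0$, its conormal derivative on $\Gamma$ is the functional $\partial_Lu:v|_\Gamma\mapsto a(u,v)$, $v\in H^1_\Gamma(\Omega)$. The measurements are the Cauchy data
$$
\mathcal C_\Gamma(L)=\big\{(u|_\Gamma,\partial_Lu):u\in H^1_\Gamma(\Omega),\ Lu=0\big\}.
$$
When the Dirichlet problem is well posed, this is the graph of the local Dirichlet-to-Neumann map. A change of variables, or a multiplication of $L$ on either side by a positive function, preserves these data if it is trivial on $\Gamma$ and preserves the energy space. Our main result says that there is no other obstruction to uniqueness. The inaccessible part of the boundary may also be unknown.

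\begin{theorem}\label{main_thm}
Let $\Omega_1,\Omega_2\subset\R^2$ be bounded Lipschitz domains which coincide in a neighborhood of $\overline\Gamma$, where $\Gamma\subset\partial\Omega_1$ is nonempty and relatively open. Let $L_j$ be admissible on $\Omega_j$, and suppose that
$$
\mathcal C_\Gamma(L_1)=\mathcal C_\Gamma(L_2).
$$
Then there are a homeomorphism $\Phi:\overline{\Omega_1}\to\overline{\Omega_2}$, quasiconformal in $\Omega_1$, and positive continuous functions $g,g^\dagger\in H^1_\loc(\Omega_1\cup\Gamma)$, such that $\Phi=\id$ and $g=g^\dagger=1$ on $\Gamma$, and
\begin{equation}\label{gauge}
a_2\big((gu)\circ\Phi^{-1},(g^\dagger v)\circ\Phi^{-1}\big)=a_1(u,v),\qquad u,v\in C_c^\infty(\Omega_1\cup\Gamma).
\end{equation}
If $A_1,A_2$ are symmetric, the two substitutions in \eqref{gauge} extend to trace-preserving isomorphisms $H^1_\Gamma(\Omega_1)\to H^1_\Gamma(\Omega_2)$.
\end{theorem}

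Conversely, such isomorphisms clearly force equality of the Cauchy data. The main application is to the equation
$$
\Div(\gamma\nabla u)+\omega^2\kappa u=0.
$$
It describes acoustic waves in a medium with density $1/\gamma$ and compressibility $\kappa$, as well as polarized electromagnetic waves in a lossless cylindrical medium.

\begin{corollary}\label{main_cor}
Let $\Omega_j$ and $\Gamma$ be as above. Let $\gamma_j$ be positive functions with $\gamma_j^{\pm1}\in L^\infty(\Omega_j)$, let $\kappa_j\in L^p(\Omega_j;\R)$, $p>1$, and put $L_j^\omega=-\Div\gamma_j\nabla-\omega^2\kappa_j$.
\begin{enumerate}
\item If $\mathcal C_\Gamma(L_1^\omega)=\mathcal C_\Gamma(L_2^\omega)$ for one $\omega>0$, then $\Omega_1=\Omega_2$, and each of the equalities $\gamma_1=\gamma_2$, $\kappa_1=\kappa_2$ implies the other.
\item If the data agree for two distinct $\omega>0$, then $\gamma_1=\gamma_2$ and $\kappa_1=\kappa_2$.
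\end{enumerate}
\end{corollary}

Calder\'on \cite{Ca80} posed his problem for bounded measurable conductivities at zero frequency, and Astala and P\"aiv\"arinta \cite{AP06} solved it in the plane. Their argument needs a d-bar equation on the whole plane of complex frequencies. A potential can create exceptional points at which that equation breaks down. The methods that handle general potentials work instead at large complex frequencies, but they need asymptotic expansions which are unavailable when the principal part is only measurable. Theorem~\ref{main_thm} allows both difficulties at once. To our knowledge, Corollary~\ref{main_cor} is new even for $\Gamma=\partial\Omega$ and $\kappa_1=\kappa_2=1$, once $\omega^2$ exceeds the first Dirichlet eigenvalue.

\subsection{Previous literature}

Global uniqueness for smooth conductivities in dimensions $n\geq3$ is due to Sylvester and Uhlmann \cite{SU87}. In those dimensions Nachman \cite{Na88} recovered a sufficiently regular density and a compressibility from two frequencies. In the plane, the conductivity problem was solved for $W^{2,p}$ coefficients by Nachman \cite{Na96}, for $W^{1,p}$ coefficients, $p>2$, by Brown and Uhlmann \cite{BU97}, and for $L^\infty$ coefficients in \cite{AP06}. Astala, Lassas and P\"aiv\"arinta \cite{ALP05} treated measurable anisotropic conductivities. When the Dirichlet operator is positive, a potential can be absorbed into the conductivity, as in Isakov and Nachman \cite{IN95}.

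For $-\Delta+q$, positivity was removed by Bukhgeim \cite{Bu08}. The integrability required of $q$ was lowered to $p>2$ in \cite{BIY15} and to $p>4/3$ in \cite{BTW20}. Feizmohammadi \cite{Fe26} and, independently, C\^arstea and Wang \cite{CW26} reached all $p>1$. The paper \cite{Fe26} is our starting point. We keep its general plan, which is to extract information at large frequencies only and to finish by unique continuation in space. Both steps are carried out by different means here. Our arguments use real coefficients in an essential way, so the complex potentials allowed in \cite{Fe26,CW26} are not covered.

Cheng and Yamamoto \cite{CY04} determined a real drift perturbing the Laplacian. With data on an arbitrary open part of the boundary, regular potentials were determined by Imanuvilov, Uhlmann and Yamamoto \cite{IUY10}, and on Riemann surfaces by Guillarmou and Tzou \cite{GT11}. General second order operators with coefficients having several derivatives are treated in \cite{IUY12}. The multiplicative obstruction at one frequency was pointed out by Arridge and Lionheart \cite{AL98}. Harrach \cite{Ha09} removed it for piecewise constant diffusion and piecewise analytic absorption. Finally, according to the recent preprint \cite{OAI26}, uniqueness fails for bounded measurable conductivities in dimension three.

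\subsection{Outline of the main ideas}

We attach a known region $O$ along $\Gamma$. Equality of the data then gives a linear bijection $T$ from solutions for $L_1$ to solutions for $L_2$, with $Tu=u$ on $O$. The goal is to show that $T$ is a weighted composition operator.

The first step concerns growth rates. For any sequence of solutions $u_N$, the regularized upper limit of $N^{-1}\log|u_N|$ is subharmonic for the complex structure defined by $A$. We derive this from the subexponential estimate of \cite{AP06}. The statement is local, and locally the lower order terms can be removed, so their size and sign play no role. The strong maximum principle turns it into a global Carleman estimate for every subharmonic weight, with a loss $e^{o(N)}$. Comparing growth rates of $u_N$ and $Tu_N$ identifies the two complex structures.

The second step shows that $T$ is local. By the Carleman estimate, $T$ preserves bounds $|u|\leq e^{Nh+o(N)}$ with $h$ harmonic. We split a solution bounded by $e^{N\sum|h_i|}$ into finitely many solutions obeying almost harmonic bounds, so $T$ preserves this bound too. The weights $\sum|h_i|$ single out points, and locality follows. The model for the splitting is the classical decomposition of entire functions of exponential type by weighted $\bpartial$ estimates; see \cite{Ho90}.

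A local operator on solutions could still have infinite order. The third step excludes this by continuation from $O$. We prove a Runge theorem for zero-free solutions of a Beltrami equation. Combined with the argument principle, it shows that $T$ preserves positivity along line segments. Hence $u\mapsto Tu(z)$ is a multiple of evaluation at $z$. This step is in the spirit of the Gleason--Kahane--\.Zelazko theorem.

\subsection{Organization of the paper}

Section~\ref{sec_prelim} contains the facts on Beltrami equations and the construction of $T$. The Carleman estimate is proved in Section~\ref{sec_carleman} and the complex structure is determined in Section~\ref{sec_complex}. Sections~\ref{sec_local} and~\ref{sec_ucp} contain the second and third steps above. The theorem and its corollary are deduced in Section~\ref{sec_proof}.

\section{Preliminaries}\label{sec_prelim}

We identify $\R^2$ with $\C$, and write $\D$ for the unit disk and $J$ for rotation by $\pi/2$. Solutions of second order equations are real-valued weak solutions. The transpose $L^\dagger$ is the operator with form $(u,v)\mapsto a(v,u)$. It is again admissible.

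\subsection{The Beltrami equation}

We consider $H^1_\loc$ solutions of the real-linear equation
\begin{equation}\label{beltrami}
\bpartial F=\nu\,\overline{\partial F},\qquad |\nu|\leq k<1,
\end{equation}
with $\nu$ complex and measurable. The following facts can be found in \cite{AIM09}. A nonconstant solution is a holomorphic function composed with a quasiconformal map. Thus its zeros are isolated and have positive index, and its real part obeys the maximum principle. The argument principle and the theorems of Rouch\'e and Hurwitz therefore apply. Locally uniform limits of solutions are solutions.

If $|\mu|\leq k$ and $\mu$ has compact support, the equation $\bpartial\chi=\mu\,\partial\chi$ has a unique $H^1_\loc$ solution with $\chi(z)=z+O(1/z)$ at infinity. This \emph{principal solution} is quasiconformal, and
\begin{equation}\label{neumann}
\bpartial\chi=\sum_{j\geq0}(\mu\mathcal S)^j\mu,
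\end{equation}
where $\mathcal S$ is the Beurling transform. The operator $\mathcal S$ is an isometry of $L^2$, and $k\|\mathcal S\|_{L^r\to L^r}<1$ for some $r>2$. Let $\cQ$ be the set of principal solutions with $|\mu|\leq k1_\D$. It is compact for uniform convergence on $\C$ and bounded in $W^{1,r}_\loc$.

The next lemma is a version, with a variable outer function, of the existence theorem of Bers and Nirenberg \cite{BN55}.

\begin{lemma}\label{lem_fixed}
Let $|\nu|\leq k1_\D$, and let $\chi\mapsto P_\chi$ be a continuous map from $\cQ$ to the nonconstant entire functions. Then $P_\chi\circ\chi$ solves \eqref{beltrami} for some $\chi\in\cQ$.
\end{lemma}

\begin{proof}
The closed convex hull $\mathcal K$ of $\cQ$ in $\id+C_0(\C)$ is compact. By Dugundji's theorem, the map $\chi\mapsto f_\chi=P_\chi'\circ\chi\in C(\overline\D)$ extends continuously to $\mathcal K$. For $\delta>0$ and $\chi\in\mathcal K$, solve
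$$
\bpartial\widetilde\chi=\nu\,\frac{(\overline{f_\chi})^2}{|f_\chi|^2+\delta}\,\overline{\partial\widetilde\chi},\qquad \widetilde\chi(z)=z+O(1/z).
$$
Since $\partial\widetilde\chi=1+\mathcal S\bpartial\widetilde\chi$, this is a contraction equation for $\bpartial\widetilde\chi\in L^r(\D)$. Its solution depends continuously on $\chi$. It lies in $\cQ$ because $|\bpartial\widetilde\chi|\leq k1_\D|\partial\widetilde\chi|$. Schauder's theorem gives a fixed point $\chi_\delta\in\cQ$.

Along a sequence $\delta\to0$, the maps $\chi_\delta$ converge uniformly and weakly in $H^1_\loc$ to some $\chi\in\cQ$. As $f_\chi$ has finitely many zeros, the coefficients converge almost everywhere. In the limit $f_\chi\bpartial\chi=\nu\,\overline{f_\chi\partial\chi}$ in $\D$, which is the assertion.
\end{proof}

\begin{lemma}\label{lem_exp}
Let $|\nu|\leq k1_\D$. There is a function $\varepsilon(t)\to0$, $t\to\infty$, such that every $F\in C(\overline\D)$ solving \eqref{beltrami} in $\D$ satisfies
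$$
\max_{\overline\D}|e^{-tz}F|\leq e^{t\varepsilon(t)}\max_{\partial\D}|e^{-tz}F|,\qquad t>0.
$$
\end{lemma}

\begin{proof}
Let $z_0\in\D$ and $F(z_0)\neq0$. Lemma~\ref{lem_fixed} gives $\chi\in\cQ$ such that
$$
G=F(z_0)\,e^{t(\chi-\chi(z_0))}
$$
solves \eqref{beltrami}. The function $G$ has no zeros, while $G-F$ vanishes at $z_0$. By Rouch\'e's theorem, $|G|\leq|F|$ at some point of $\partial\D$. Hence
$$
|e^{-tz_0}F(z_0)|\leq e^{2t\|\chi-\id\|_\infty}\max_{\partial\D}|e^{-tz}F|.
$$
Moreover, for a constant $\lambda$ of modulus one,
\begin{equation}\label{chi_eq}
\bpartial\chi=\lambda\nu e^{-2\i t\im\chi}\,\overline{\partial\chi}.
\end{equation}
It remains to show that solutions $\chi\in\cQ$ of \eqref{chi_eq} tend to $\id$ as $t\to\infty$, uniformly in $\lambda$. For real $\nu$ this is proved in \cite[Section~7]{AP06}. We repeat the argument to cover complex $\nu$.

By compactness it suffices to consider sequences $t_n\to\infty$, $\lambda_n\to\lambda$, $\chi_n\to\chi$ and to prove that $\chi=\id$. The inverse $\chi_n^{-1}$ is the principal solution with coefficient
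$$
\mu_n=\alpha_ne_n,\qquad \alpha_n=-\lambda_n\,\nu\circ\chi_n^{-1},\qquad e_n(z)=e^{-2\i t_n\im z}.
$$
The $\alpha_n$ have supports in a fixed disk. They converge in measure to $\alpha=-\lambda\,\nu\circ\chi^{-1}$, by Lusin's theorem and the $L^{r/2}_\loc$ bound on the Jacobians of $\chi_n$. The Fourier multiplier of $\mathcal S$ is $\overline\xi/\xi$, so $e_n^{-j}\mathcal S(e_n^jf)\to-f$ in $L^2$ for all $f\in L^2$ and $j\geq1$. By induction,
$$
\big\|(\mu_n\mathcal S)^j\mu_n-(-1)^j\alpha^{j+1}e_n^{j+1}\big\|_{L^2}\longrightarrow0.
$$
Thus each term of \eqref{neumann} tends weakly to zero, and the $j$th term has norm at most $Ck^j$. It follows that $\bpartial\chi^{-1}=0$, so $\chi=\id$.
\end{proof}

\subsection{Local removal of the lower order terms}

By \cite{St65,Me63}, solutions of admissible equations are continuous and belong locally to $W^{1,r}$ for some $r>2$. Each of their $H^1$ and $L^\infty$ norms controls the other on a smaller set. On a sufficiently small disk the form is coercive on $H^1_0$. The solution with boundary value $1$ on such a disk is uniformly close to $1$, so positive solutions exist locally.

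Admissibility is locally invariant under quasiconformal changes of variables, at the cost of decreasing $p$. Indeed, $|b|^2$, $|c|^2$ and $|q|$ transform like densities up to bounded factors. The claim follows from H\"older's inequality and the higher integrability of the Jacobian. In isothermal coordinates the symmetric part of $A$ is scalar. We use the following reduction of Alessandrini \cite{Al12}.

\begin{lemma}\label{lem_reduction}
In an isothermal coordinate, let $w,w^\dagger$ be positive solutions for $L,L^\dagger$ near a closed disk $\overline B$. Then
\begin{equation}\label{reduced}
a(wu,w^\dagger v)=\int(\gamma I+sJ)\nabla u\cdot\nabla v\,dx,\qquad u\in H^1(B),\ v\in H^1_0(B),
\end{equation}
with $\gamma>0$ and $\gamma,\gamma^{-1},s\in L^\infty(B)$. Moreover, $L(wu)=0$ in $B$ if and only if $u$ is the real part of a solution $F$ of \eqref{beltrami} with
$$
\nu=\frac{1-\gamma-\i s}{1+\gamma+\i s}.
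$$
\end{lemma}

\begin{proof}
Put $\beta=w^\dagger(A\nabla w+bw)-w(A^{\mathsf T}\nabla w^\dagger+cw^\dagger)$. Let $u,v$ be smooth, one of them compactly supported. Subtracting $a(w,w^\dagger uv)=0$ gives
$$
a(wu,w^\dagger v)=\int\big(ww^\dagger A\nabla u\cdot\nabla v-v\,\beta\cdot\nabla u\big)\,dx.
$$
The choice $v=1$ shows that $\Div\beta=0$. Hence $\beta=-J\nabla s_0$ with $s_0\in W^{1,r}(B)\subset L^\infty(B)$. Integration by parts yields \eqref{reduced} with $\gamma I+sJ=ww^\dagger A+s_0J$.

The equation for $u$ says that there is a real function $u^*$ with $\nabla u^*=J(\gamma I+sJ)\nabla u$. In complex notation, $\bpartial u^*=\i(\gamma+\i s)\bpartial u$. This is \eqref{beltrami} for $F=u+\i u^*$.
\end{proof}

In particular, a solution in a connected open set which vanishes on an open subset is zero. The conjugate $u^*$ also solves a uniformly elliptic equation. Its oscillation on a disk is therefore controlled by the $H^1$ or $L^\infty$ norm of $u$ on a larger disk.

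\subsection{The transfer map}

Assume from now on the hypotheses of Theorem~\ref{main_thm}. Let $W\supset\overline\Gamma$ be an open set in which the domains coincide. Choose a smooth vector field $Y$ pointing transversally out of $\Omega_1$, and $0\leq\theta\in C_c^\infty(W)$ with $\{\theta>0\}\cap\partial\Omega_1=\Gamma$. Let $M_j$ be the image of $\Omega_j$ under the flow of $\theta Y$ for a short time. It is a Lipschitz domain, and
$$
M_j=\Omega_j\cup\Gamma\cup O,
$$
where $O=M_j\setminus\overline{\Omega_j}$ is independent of $j$ and $\Gamma\subset\overline O\subset W$. Extend $L_j$ to $M_j$ by $-\Delta$ on $O$, and keep the notation $a_j$ for the extended form. Fix an open disk $D\Subset O$ with center $o$, and set
$$
X_j=M_j\setminus\overline D,\qquad \cV_j=\{u\in H^1_0(M_j):L_ju=0\text{ in }X_j\}.
$$
Define $\cV_j^\dagger$ in the same way using $L_j^\dagger$.

\begin{lemma}\label{lem_transfer}
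There are linear bijections $T:\cV_1\to\cV_2$ and $T^\dagger:\cV_1^\dagger\to\cV_2^\dagger$ which do not change the values of functions on $O$.
\end{lemma}

\begin{proof}
Given $u\in\cV_1$, let $u_2\in H^1_\Gamma(\Omega_2)$ be a solution for $L_2$ with the Cauchy data of $u|_{\Omega_1}$. Define $Tu=u_2$ in $\Omega_2$ and $Tu=u$ in $O$. Take $\eta\in C_c^\infty(W)$ equal to $1$ near $\overline O$. Then $Tu-\eta u\in H^1_0(\Omega_2)$, so $Tu\in H^1_0(M_2)$. Equality of the conormal derivatives gives $a_2(Tu,v)=a_1(u,\eta v)=0$ for $v\in C_c^\infty(X_2)$. By unique continuation, an element of $\cV_j$ is determined by its restriction to $O$. So $T$ is well defined and linear, and exchanging the indices gives its inverse.

To construct $T^\dagger$ we check that the transposes have equal Cauchy data. In this paragraph the forms are taken over $\Omega_j$. Let $v_1\in H^1_\Gamma(\Omega_1)$ solve $L_1^\dagger v_1=0$. By hypothesis, the functional
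$$
u\longmapsto a_2(u,\eta v_1)-\langle\partial_{L_1^\dagger}v_1,u|_\Gamma\rangle
$$
vanishes on the kernel of $L_2:H^1_\Gamma(\Omega_2)\to H^{-1}(\Omega_2)$. The range of this operator is closed, since its restriction to $H^1_0$ is Fredholm. Hence the functional equals $a_2(\cdot,v_0)$ for some $v_0\in H^1_0(\Omega_2)$. Then $\eta v_1-v_0$ is a solution for $L_2^\dagger$ with the Cauchy data of $v_1$.
\end{proof}

\subsection{The double and its weights}

We omit the index $j$ until the end of Section~\ref{sec_carleman}. Let $\widehat M$ be the closed surface obtained by gluing two copies of $\overline M$ along $\partial M$, and let $\iota$ exchange the copies. Near $\partial M$ we use bi-Lipschitz charts obtained by flattening the boundary and reflecting. The sum of the forms on the two copies is a form $\widehat a$ which is admissible in every chart. We extend functions $u\in H^1_0(M)$ to be odd under $\iota$. Then
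\begin{equation}\label{odd}
\widehat a(u,v)=a(u,v-v\circ\iota),\qquad v\in H^1(\widehat M),
\end{equation}
and $(v-v\circ\iota)|_M\in H^1_0(M)$. In particular, elements of $\cV$ extend as solutions across $\partial M$.

By the measurable Riemann mapping theorem, isothermal coordinates for the symmetric part of the principal coefficient make $\widehat M$ a compact Riemann surface. The involution $\iota$ is antiholomorphic. We call a function on a relatively open subset of $\overline M$ harmonic or subharmonic if its \emph{even} extension has that property on $\widehat M$. Put
$$
\cP=\{\phi\in C(\overline M):\phi\text{ is subharmonic near }\overline X\},\qquad \cH=\cP\cap(-\cP).
$$

Let $\mathcal R$ be the set of meromorphic functions $H$ on $\widehat M$ with poles only in $\{o,\iota o\}$ and with $H\circ\iota=\overline H$. Every meromorphic function with poles only in $\{o,\iota o\}$ belongs to $\mathcal R+\i\mathcal R$. By the Riemann--Roch theorem, such functions generate the field of meromorphic functions, and they take arbitrary values on any finite set avoiding $o$ and $\iota o$. For $H\in\mathcal R$, the function $\re H$ belongs to $\cH$ after being cut off near $o$.

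\begin{lemma}\label{lem_peak}
Let $V_0$ be an open neighborhood of $x\in X$. There are $h_1,\dots,h_m\in\cH$ such that $\rho=\sum_i|h_i|-1\in\cP$ satisfies $\rho(x)=-1$ and $\rho\geq1$ on $\overline M\setminus V_0$.
\end{lemma}

\begin{proof}
By compactness it suffices to find, for each $y\ne x$, some $h\in\cH$ with $h(x)=0\neq h(y)$. If $y\in D$, take a bump function in $D$. Otherwise, take a function in $\mathcal R+\i\mathcal R$ which equals $0$ at $x,\iota x$ and $1$ at $y,\iota y$. Use the even part of its real part, cut off near $o$.
\end{proof}

\section{Indicators and the Carleman estimate}\label{sec_carleman}

The \emph{indicator} of a sequence $u_N\in H^1_\loc(V)$, $N\in\mathbb N$, on an open set $V\subset\widehat M$ is
$$
\psi(x)=\inf_{E\ni x}\ \limsup_{N\to\infty}\frac1N\log\|u_N\|_{H^1(E)},
$$
where $E$ runs over open neighborhoods of $x$. It is upper semicontinuous. For solutions, the $H^1$ norm may be replaced by the supremum norm. We regard the constant $-\infty$ as subharmonic.

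\begin{proposition}\label{prop_subharmonic}
If the $u_N$ are solutions in $V$ and $\psi<+\infty$, then $\psi$ is subharmonic.
\end{proposition}

\begin{proof}
Suppose not. Then, in a holomorphic coordinate, there are a point $z_0$ with $\psi(z_0)$ finite and a quadratic polynomial $P$ with $\Delta P<0$, such that $\psi-P$ has a strict local maximum at $z_0$.

We first arrange that $\nabla P(z_0)\neq0$, giving up strictness, by a standard device for viscosity solutions (compare \cite{IS13}). If the gradient vanishes, we may assume that $z_0=0$ and $P=\alpha x^2-\beta y^2$ with $\beta>0$. For small $\varepsilon>0$, the function $\psi-P+\varepsilon|y|$ has a local maximum at a nearby point $(x_1,y_1)$, say with $y_1\geq0$. Then $\psi-(P-\varepsilon y)$ has a local maximum there too, and $\partial_y(P-\varepsilon y)=-2\beta y_1-\varepsilon\neq0$.

Now write $P=P(z_0)+\re\zeta-c_1|z-z_0|^2$, where $c_1>0$ and $\zeta$ is a holomorphic polynomial with a simple zero at $z_0$. Use $\zeta$ as the coordinate. Multiplying $u_N$ by $e^{-N\psi(z_0)}$, we may assume that $\psi(z_0)=0$. Fix $R>0$ so small that Lemma~\ref{lem_reduction} applies on $|\zeta|\leq R$ and, for some $\delta>0$,
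$$
\psi\leq\re\zeta-2\delta\qquad\text{on }|\zeta|=R.
$$
Let $F_N$ be the solution of \eqref{beltrami} near this disk with $\re F_N=u_N/w$ and $\im F_N(-R)=0$. Cover the circle by finitely many small disks $E$ such that, for large $N$,
$$
\sup_E|\re F_N|+\operatorname*{osc}_E\im F_N\leq\inf_Ee^{N(\re\zeta-\delta)}.
$$
The function $\re\zeta$ increases along both half-circles starting at $-R$. Summing the oscillations along them gives $|F_N|\leq Ce^{N(\re\zeta-\delta)}$ on the circle. After rescaling, Lemma~\ref{lem_exp} with $t=NR$ yields $\psi(z_0)\leq-\delta$, a contradiction.
\end{proof}

For $\phi\in C(\overline M)$ define
$$
\|u\|_{\phi,E}^2=\int_{E\cap M}e^{-2\phi}\big(|\nabla u|^2+u^2\big)\,dx,\qquad \|u\|_\phi=\|u\|_{\phi,M}.
$$
An inequality containing $e^{o(N)}$ means the following: for every $\varepsilon>0$ it holds with $e^{\varepsilon N}$ once $N$ exceeds a threshold. The threshold may depend on the operator, weights and cutoffs, but not on the functions being estimated.

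\begin{proposition}[The Carleman estimate]\label{prop_carleman}
If $\phi\in\cP$, then for all $v\in H^1_0(X)$,
\begin{equation}\label{carleman}
\|v\|_{-N\phi}\leq e^{o(N)}\sup\big\{|a(v,u)|:u\in H^1_0(M),\ \|u\|_{N\phi}\leq1\big\}.
\end{equation}
\end{proposition}

\begin{proof}
Otherwise there are $\delta>0$ and, for infinitely many $N$, functions $v_N$ with $\|v_N\|_{-N\phi}=1$ for which the supremum is at most $e^{-3\delta N}$. Put $v_N=0$ for the remaining $N$. Extend $v_N$ by zero to $D$ and oddly to $\widehat M$, and let $\psi$ be the indicator. The normalization and compactness give $\max_{\overline M}(\psi+\phi)=0$. The set $Z\subset\overline M$ where the maximum is attained is closed. It is contained in $\overline X$, since $\psi=-\infty$ in $D$.

Let $x\in Z$. Choose a small disk $V\subset\widehat M$ about $x$ on which the form is coercive, and on which $\phi$ is subharmonic with oscillation less than $\delta$. Put $\beta=-\phi(x)-2\delta$. By \eqref{odd}, $\|Lv_N\|_{H^{-1}(V)}\leq Ce^{N\beta}$. Solving a Dirichlet problem, we see that $v_N$ differs from a solution in $V$ by $O(e^{N\beta})$ in $H^1(V)$. By Proposition~\ref{prop_subharmonic}, $\max(\psi,\beta)$ is subharmonic in $V$.

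Since $\beta+\phi<0$ in $V$, the subharmonic function $\max(\psi,\beta)+\phi$ is nonpositive. It vanishes at $x$, hence throughout $V$. Thus $\psi+\phi=0$ in $V$, and $Z$ is open in $\overline M$. Connectedness gives $Z=\overline M$, contradicting $Z\subset\overline X$.
\end{proof}

\begin{lemma}\label{lem_consequences}
\begin{enumerate}
\item If $h\in\cH$, then $\|u\|_{Nh}\leq e^{o(N)}\|u\|_{Nh,O}$ for all $u\in\cV$.
\item Let $\phi\in\cP$, let $\eta\in C^\infty(\overline M)$, and let $E$ be an open neighborhood of $\supp\nabla\eta$. Let $u$ be either an element of $\cV$, or an $H^1$ solution in an open set $V\Subset X$ containing $E\cup\supp\eta$. For large $N$ there is $r_N\in H^1_0(M)$ with
$$
\eta u-r_N\in\cV,\qquad \|r_N\|_{N\phi}\leq e^{o(N)}\|u\|_{N\phi,E}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We have
$$
a(\eta u,v)-a(u,\eta v)=\int\big(uA\nabla\eta\cdot\nabla v-vA\nabla u\cdot\nabla\eta+uv(c-b)\cdot\nabla\eta\big)\,dx.
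$$
Cover $\supp\nabla\eta$ by finitely many open subsets of $E$ on which the weight has small oscillation. A partition of unity and the Sobolev embedding give, for any continuous $\phi$,
\begin{equation}\label{commutator}
|a(\eta u,v)-a(u,\eta v)|\leq e^{o(N)}\|u\|_{N\phi,E}\|v\|_{-N\phi}.
\end{equation}

For (1), take $\eta=0$ near $\overline D$ with $1-\eta\in C_c^\infty(O)$. Then $a(u,\eta v)=0$ for all $v\in H^1_0(M)$. Apply \eqref{carleman} to $\eta u$ with weight $-h$, and use \eqref{commutator} with weight $h$.

In (2), $a(u,\eta v)=0$ for $v\in H^1_0(X)$. By \eqref{commutator} and Proposition~\ref{prop_carleman} for $L^\dagger$, the rule $a(\cdot,v)\mapsto a(\eta u,v)$ defines a functional on a subspace of the dual of $(H^1_0(M),\|\cdot\|_{N\phi})$. Its norm is at most $e^{o(N)}\|u\|_{N\phi,E}$. The Hahn--Banach theorem and reflexivity give $r_N$ with this bound and with $a(r_N,v)=a(\eta u,v)$ for all $v\in H^1_0(X)$.
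\end{proof}

Taking $h=0$ in (1) shows that $T$ and $T^{-1}$ are bounded in $H^1$.

\section{Determination of the complex structure}\label{sec_complex}

\begin{lemma}\label{lem_harmonic}
For every $h\in\cH_1$ there is a harmonic function $\widetilde h$ on $\overline{M_2}\setminus\overline D$ which equals $h$ on $O\setminus\overline D$.
\end{lemma}

\begin{proof}
Take concentric disks $V_0\Subset V\Subset O\setminus\overline D$ with center $x$, and $\eta\in C_c^\infty(V)$ equal to $1$ near $\overline{V_0}$. Let $\rho$ be given by Lemma~\ref{lem_peak}. Write $h=\re H$ in $V$, with $H$ holomorphic and $H(x)$ real. For $\varepsilon>0$, apply Lemma~\ref{lem_consequences}(2) with $\phi=h+\varepsilon\rho$ and $E=V\setminus\overline{V_0}$. For large $N$ we obtain
$$
u_N=\eta\re e^{NH}-r_N\in\cV_1,\qquad \|r_N\|_{N(h+\varepsilon\rho)}\leq1.
$$
Since $r_N$ is harmonic near $x$ and $\rho(x)=-1$, we have for large $N$
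$$
u_N(x)\geq\tfrac12e^{Nh(x)},\qquad \|u_N\|_{Nh}\leq e^{C\varepsilon N},
$$
with $C$ independent of $\varepsilon$. Let $\varepsilon=\varepsilon_N$ tend to zero sufficiently slowly. The resulting sequence has indicator at most $h$, with equality at $x$. By Proposition~\ref{prop_subharmonic} and the strong maximum principle, its indicator equals $h$ on $\overline{M_1}\setminus\overline D$.

As $T$ is bounded, the indicator $\psi_+$ of $Tu_N$ is bounded above. It is subharmonic on $\overline{M_2}\setminus\overline D$ and equals $h$ on $O\setminus\overline D$. Starting from $-h$, we obtain in the same way a subharmonic $\psi_-$ which equals $-h$ there. The even extension of $\psi_++\psi_-$ is subharmonic on $\widehat M_2\setminus(\overline D\cup\iota\overline D)$ and vanishes near the boundary of this connected set. By the strong maximum principle it is zero. Hence $\widetilde h=\psi_+=-\psi_-$ is harmonic.
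\end{proof}

The recovery of a surface from its harmonic functions goes back to Lassas and Uhlmann \cite{LU01}. We use an algebraic argument, as did Belishev \cite{Be03}.

\begin{proposition}\label{prop_complex}
There is a biholomorphism $\Phi:\widehat M_1\to\widehat M_2$ which maps $M_1$ onto $M_2$ and equals the identity on $O$.
\end{proposition}

\begin{proof}
Let $H\in\mathcal R_1$ be nonconstant. Apply Lemma~\ref{lem_harmonic} to $h_1=\re H$ and $h_2=\re H^2$, cut off near $o$, and extend the results evenly. The quotient of holomorphic one-forms
$$
\widetilde H=\frac{\partial\widetilde h_2}{2\,\partial\widetilde h_1}
$$
equals $H$ on $O\setminus\overline D$ and satisfies $\widetilde H\circ\iota=\overline{\widetilde H}$. It therefore extends meromorphically to $\widehat M_2$.

Since $\mathcal R_1$ generates the function field over $\C$, every meromorphic $H$ on $\widehat M_1$ agrees on $O$ with a unique meromorphic $\widetilde H$ on $\widehat M_2$. The same holds with the indices exchanged. The resulting isomorphism of function fields is induced by a biholomorphism $\Phi$, with $\widetilde H\circ\Phi=H$. Meromorphic functions separate points, so $\Phi=\id$ on $O$. For $H\in\mathcal R_1$ we also have $\widetilde H\circ\iota\circ\Phi\circ\iota=H$, whence $\Phi\circ\iota=\iota\circ\Phi$. Finally, $M_j$ is the component containing $O$ of the complement of the fixed set of $\iota$. Thus $\Phi(M_1)=M_2$.
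\end{proof}

In the bi-Lipschitz charts of the doubles, $\Phi$ is quasiconformal. Hence it preserves $H^1$ and $H^1_0$, and the pullback of $L_2$ is admissible up to the boundary of $M_1$. We replace $L_2$ by this pullback and transport $T,T^\dagger$ accordingly. From now on, the two operators have the same $M$, $X$, complex structure, $\cP$ and $\cH$.

\section{Locality of the transfer map}\label{sec_local}

The results of this section apply equally to $T$, $T^\dagger$ and their inverses.

\begin{proposition}\label{prop_convex}
Let $h_1,\dots,h_m\in\cH$ and $\phi=\sum_i|h_i|$. Then
\begin{equation}\label{convex}
\|Tu\|_{N\phi}\leq e^{o(N)}\|u\|_{N\phi},\qquad u\in\cV_1.
\end{equation}
\end{proposition}

\begin{proof}
For a product of closed intervals $Q\subset[-1,1]^m$, define
$$
\phi_Q=\max_{t\in Q}\sum_it_ih_i\in\cP,\qquad
\ell(Q)=\limsup_{N\to\infty}\frac1N\log\sup_{0\ne u\in\cV_1}\frac{\|Tu\|_{N\phi_Q}}{\|u\|_{N\phi_Q}}.
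$$
We must prove that $\ell([-1,1]^m)\leq0$. Since $Tu=u$ on $O$, Lemma~\ref{lem_consequences}(1) gives $\|Tu\|_{Nh}\leq e^{o(N)}\|u\|_{Nh}$ for $h\in\cH$. The weight $\phi_Q$ is within $C\diam Q$ of such an $h$, so
\begin{equation}\label{smallbox}
\ell(Q)\leq 2C\diam Q.
\end{equation}

Bisect the $i$th side of $Q$. Let $Q_+$ and $Q_-$ be the upper and lower halves, and let $Q_0=Q_+\cap Q_-$. Then $\phi_{Q_0}\leq\phi_{Q_\pm}\leq\phi_Q$, and for $\varepsilon>0$,
$$
\phi_Q\leq\phi_{Q_\pm}+\varepsilon\ \text{ on }\{\pm h_i>-\varepsilon\},\qquad
\phi_Q\leq\phi_{Q_0}+\varepsilon\ \text{ on }E=\{|h_i|<\varepsilon\}.
$$
Choose a smooth $\eta$ with $\supp\eta\subset\{h_i>-\varepsilon\}$ and $\supp(1-\eta)\subset\{h_i<\varepsilon\}$. Given $u\in\cV_1$, apply Lemma~\ref{lem_consequences}(2) with the weight $\phi_{Q_0}$, and put
$$
u_+=\eta u-r_N,\qquad u_-=(1-\eta)u+r_N.
$$
Both functions lie in $\cV_1$, their sum is $u$, and
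$$
\|u_\pm\|_{N\phi_{Q_\pm}}\leq e^{\varepsilon N+o(N)}\|u\|_{N\phi_Q}.
$$
Also $\|Tu\|_{N\phi_Q}\leq\sum_\pm\|Tu_\pm\|_{N\phi_{Q_\pm}}$. As $\varepsilon$ is arbitrary,
$$
\ell(Q)\leq\max\{\ell(Q_+),\ell(Q_-)\}.
$$
Repeated bisection and \eqref{smallbox} finish the proof.
\end{proof}

By a \emph{local map} we mean a family of linear maps, one for each open set $V$, from the solutions of one equation in $V$ to those of another in $V$. The maps are required to commute with restriction and to be continuous for locally uniform convergence.

\begin{proposition}\label{prop_local}
The map $T$ extends to an invertible local map on $X$, which is the identity on $O\cap X$. Near any point of its domain, a local solution for $L_1$ is an $H^1$ limit of elements of $\cV_1$.
\end{proposition}

\begin{proof}
Let $V_0\Subset V\Subset X$ be disks centered at $x$. Take $\eta\in C_c^\infty(V)$ equal to $1$ near $\overline{V_0}$, and take $\rho$ from Lemma~\ref{lem_peak}. The set $V_1=\{\rho<-1/2\}\subset V_0$ is a neighborhood of $x$. Let $u\in H^1(V)$ solve $L_1u=0$. For $N\geq N_0$, with $N_0$ independent of $u$, Lemma~\ref{lem_consequences}(2) gives
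$$
u_N=\eta u-r_N\in\cV_1,\qquad \|r_N\|_{N\rho}\leq\|u\|_{H^1(V)}.
$$
Thus $u_N\to u$ in $H^1(V_1)$, and $\|u_{N+1}-u_N\|_{N\rho}\leq C\|u\|_{H^1(V)}$. Adding a constant to the weight does not affect \eqref{convex}, so
$$
\|Tu_{N+1}-Tu_N\|_{H^1(V_1)}\leq e^{-N/2+o(N)}\|u\|_{H^1(V)}.
$$
Since $T$ is bounded, it follows that $Tu_N$ converges in $H^1(V_1)$ to a solution for $L_2$, with
\begin{equation}\label{local_est}
\big\|\lim_NTu_N\big\|_{H^1(V_1)}\leq C\|u\|_{H^1(V)}.
\end{equation}

If $u$ is the restriction of an element of $\cV_1$, then $u-u_N=(1-\eta)u+r_N$ stays bounded in the norms $\|\cdot\|_{N\rho}$. By \eqref{convex}, the limit in \eqref{local_est} is then $Tu$. As $V$ can be taken arbitrarily small, we conclude that if a sequence in $\cV_1$ tends to zero in $H^1$ near $x$, so does its image under $T$.

For a general local solution $u$, the germ of $\lim Tu_N$ at $x$ is therefore independent of the approximating sequence. These germs define a solution $Tu$ on the domain of $u$. Continuity follows from \eqref{local_est} and interior estimates. The same construction for $T^{-1}$ gives the inverse.
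\end{proof}

\section{Unique continuation for local maps}\label{sec_ucp}

We first prove the Runge theorem for zero-free solutions.

\begin{lemma}\label{lem_runge}
Let $|\nu|\leq k1_\D$. Let $E_1,E_2\Subset\D$ be smooth Jordan domains with disjoint closures, and put $E=E_1\cup E_2$. Suppose that $F$ solves \eqref{beltrami} near $\overline E$ and that $\re F>0$. Then there are solutions $F_n$ of \eqref{beltrami} in $\C$, without zeros, which converge to $F$ locally uniformly in $E$.
\end{lemma}

\begin{proof}
Fix $z_i\in E_i$. For $\chi\in\cQ$, let $F_\chi$ be the function on $E$ with the following properties: $F_\chi\circ\chi^{-1}$ is holomorphic, $\re F_\chi$ extends continuously to $\overline E$, and
$$
\re F_\chi=\re F\ \text{ on }\partial E,\qquad \im F_\chi(z_i)=\im F(z_i).
$$
It is obtained by solving the Dirichlet problem for the Laplacian in the Jordan domains $\chi(E_i)$. We have $\re F_\chi>0$, so the principal logarithm of $F_\chi$ is defined. If $\chi_n\to\chi$, Rad\'o's theorem shows that the normalized Riemann maps onto $\chi_n(E_i)$ converge uniformly on the closed disk. By the Poisson formula, $F_{\chi_n}\to F_\chi$ locally uniformly in $E$.

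Exhaust $E$ by compact sets $K_n$, each a union of two disjoint closed Jordan domains, and fix $n$. For each $\chi\in\cQ$, the classical Runge theorem gives a polynomial $P$ with
\begin{equation}\label{runge_ineq}
\max_{K_n}|P\circ\chi-\log F_\chi|<1/n.
\end{equation}
This condition is open in $\chi$ and convex in $P$. A finite partition of unity on the compact space $\cQ$ gives polynomials $P_\chi$ of bounded degree which satisfy \eqref{runge_ineq} and depend continuously on $\chi$. Adding a small multiple of a monomial of higher degree makes all of them nonconstant. By Lemma~\ref{lem_fixed}, applied to $e^{P_\chi}$, there is $\chi_n\in\cQ$ such that
$$
F_n=\exp(P_{\chi_n}\circ\chi_n)
$$
solves \eqref{beltrami}.

Pass to a subsequence with $\chi_n\to\chi$. By \eqref{runge_ineq}, $F_n\to F_\chi$ locally uniformly in $E$, so $F_\chi$ solves \eqref{beltrami} there. The real part of the solution $F_\chi-F$ vanishes on $\partial E$, hence in $E$. The normalization at $z_i$ gives $F_\chi=F$.
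\end{proof}

\begin{proposition}\label{prop_ucp}
For $j=1,2$, let $\sigma_j=\gamma_jI+s_jJ$ be real, bounded and uniformly elliptic in $\D$. Let $\mathcal T$ be a local map from the solutions for $\Div\sigma_1\nabla$ to those for $\Div\sigma_2\nabla$, with $\mathcal T1=1$. Suppose that $\sigma_1=\sigma_2$ and $\mathcal T=\id$ on an open disk $U_0\Subset\D$. Then $\mathcal Tu=u$ for every solution $u$ in $\D$.
\end{proposition}

\begin{proof}
Let $\nu_j$ be the Beltrami coefficients from Lemma~\ref{lem_reduction}, extended by zero. Fix $z\in\D\setminus U_0$. Let $B\Subset\D$ be the hyperbolic disk centered at $z$ whose boundary passes through the center of $U_0$. Choose a closed arc $\alpha\subsetneq\partial B$ such that the closure of $\partial B\setminus\alpha$ lies in $U_0$. Let $S\subset B$ be the line segment joining a point $z_*\in U_0\cap B$ to $z$.

\emph{Step 1: if $u$ is a solution near $S$ and $u>0$ on $S$, then $\mathcal Tu(z)>0$.} Suppose not. Since $\mathcal Tu(z_*)=u(z_*)>0$, the function $\mathcal Tu$ vanishes at some $z_0\in S$. Choose smooth Jordan domains $E_1\supset S$ and $E_2\supset\alpha$ with disjoint closures in $\D$, such that $E_1\subset B$ and $u$ is a positive solution near $\overline{E_1}$. Near $\overline{E_1}$, let $F$ and $G$ solve the Beltrami equations with coefficients $\nu_1$ and $\nu_2$, respectively, with
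$$
\re F=u,\qquad \re G=\mathcal Tu,\qquad G(z_0)=0,\qquad F(z_*)=G(z_*).
$$
By Lemma~\ref{lem_runge}, there are zero-free $\nu_1$-solutions $F_n$ which tend to $F$ in $E_1$ and to $1$ in $E_2$, locally uniformly. Let $G_n$ be the $\nu_2$-solution in $\D$ with
$$
\re G_n=\mathcal T(\re F_n),\qquad G_n=F_n\ \text{ on }U_0.
$$
The second requirement fixes the imaginary constant. It can be met because the equations and the real parts agree on the connected set $U_0$.

Since $\mathcal T$ is a local map, $\re G_n$ tends to $\re G$ in $E_1$ and to $1$ in $E_2$. Both sets are connected and meet $U_0$. The interior estimate for conjugates therefore gives
$$
G_n\to G\ \text{ in }E_1,\qquad G_n\to1\ \text{ in }E_2,
$$
locally uniformly. For large $n$ we thus have $|G_n-F_n|<|F_n|$ on $\alpha$. On the rest of $\partial B$ we have $G_n=F_n$. So $G_n$ has the same winding number along $\partial B$ as $F_n$, namely zero. By the argument principle, $G_n$ has no zeros in $B$. But $G(z_0)=0\neq G(z_*)$, contradicting Hurwitz's theorem.

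\emph{Step 2.} Apply Step 1 to $C\pm u$ with $C>\max_S|u|$. This gives $|\mathcal Tu(z)|\leq\max_S|u|$ for all solutions $u$ near $S$. Hence there is a finite measure $m$ on $S$, with $m(S)=1$, such that $\mathcal Tu(z)=\int u\,dm$ for these $u$. A different choice of $z_*$ gives a segment $S'$ with $S\cap S'=\{z\}$ and a corresponding measure $m'$. The difference $m-m'$ annihilates all solutions near $S\cup S'$.

Let $\varphi\in C_c^\infty(\D)$, and let $S_\varepsilon$ be the $\varepsilon$-neighborhood of $S\cup S'$. Solve
$$
\Div(\sigma_1\nabla r_\varepsilon)=\Div(1_{S_\varepsilon}\sigma_1\nabla\varphi),\qquad r_\varepsilon\in H^1_0(\D).
$$
Then $\varphi-r_\varepsilon$ is a solution in $S_\varepsilon$, and $\|r_\varepsilon\|_\infty\leq C|S_\varepsilon|^{1/4}\to0$ by \cite{St65}. Thus $m-m'$ annihilates $\varphi$. It follows that $m=m'$. This measure is supported at $z$ and has mass one, so $\mathcal Tu(z)=u(z)$.
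\end{proof}

\section{Proof of Theorem~\ref{main_thm}}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
We keep the reduction made after Proposition~\ref{prop_complex}, and regard $T,T^\dagger$ as local maps. Let $U\subset X$ be the set of points having a neighborhood with the following two properties. First, $T$ and $T^\dagger$ are multiplications there by positive functions $g,g^\dagger$ of class $W^{1,r}$ for some $r>2$. Second,
\begin{equation}\label{local_gauge}
a_2(gu,g^\dagger v)=a_1(u,v)
\end{equation}
for $H^1$ functions $u,v$ with $v$ compactly supported in that neighborhood. The set $U$ is open and contains $O\cap X$, where $g=g^\dagger=1$. We show that it is closed in $X$.

Let $x\in\overline U\cap X$. The functionals $w\mapsto w(x)$ and $w\mapsto Tw(x)$ on germs of solutions are both nonzero, because $T$ is invertible and positive solutions exist locally. Choose $w_1$ with $w_1(x)>0$ such that $w_2=Tw_1$ does not vanish at $x$. Choose $w_1^\dagger$ and $w_2^\dagger=T^\dagger w_1^\dagger$ likewise. Take a holomorphic coordinate disk $\D$ about $x$ such that none of the four functions vanishes on its closure. Since $\D$ meets $U$, all four are positive. Lemma~\ref{lem_reduction} gives
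$$
\widetilde a_j(u,v):=a_j(w_ju,w_j^\dagger v)=\int\sigma_j\nabla u\cdot\nabla v\,dx,\qquad \sigma_j=\gamma_jI+s_jJ.
$$

On a small disk $U_0\Subset U\cap\D$ we have $g=w_2/w_1$ and $g^\dagger=w_2^\dagger/w_1^\dagger$, so $\widetilde a_1=\widetilde a_2$ there. Hence $\gamma_1=\gamma_2$ and $s_1-s_2$ is constant on $U_0$. Adding a constant to $s_2$ does not change $\widetilde a_2$, so we may assume that $\sigma_1=\sigma_2$ on $U_0$. Apply Proposition~\ref{prop_ucp} to the local maps
$$
u\longmapsto T(w_1u)/w_2,\qquad v\longmapsto T^\dagger(w_1^\dagger v)/w_2^\dagger,
$$
the second with the matrices $\sigma_j^{\mathsf T}$. Both are the identity on solutions in $\D$. By the density statement in Proposition~\ref{prop_local}, they are the identity on all local solutions. Thus $T$ and $T^\dagger$ are multiplications by $w_2/w_1$ and $w_2^\dagger/w_1^\dagger$ throughout $\D$. Moreover, the two reduced equations have the same local solutions, and so do their transposes.

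To compare the forms, let $G_j(z,y)$ be the Dirichlet Green function of $-\Div\sigma_j\nabla$ in $\D$; see \cite{DK09}. Both $G_1(\cdot,y)$ and $G_2(\cdot,y)$ are positive solutions of one equation in $\D\setminus\{y\}$, vanishing on $\partial\D$. Any two such solutions are proportional. Indeed, Harnack's inequality on small circles about $y$ and the maximum principle show that they are comparable. Subtract from one the largest multiple of the other which lies below it. The remainder is either zero or again comparable to both, and the latter would contradict maximality.

Therefore $G_2/G_1$ is independent of $z$. By the same argument for the transposes, it is independent of $y$. Hence $\widetilde a_1$ is a constant multiple of $\widetilde a_2$, and the constant is $1$ because the forms agree on $U_0$. This proves \eqref{local_gauge} in $\D$, so $x\in U$.

As $X$ is connected, $U=X$. The local multipliers are uniquely determined, so they patch together. Extend them by $1$ to $\overline D$. By a partition of unity, \eqref{local_gauge} holds for all $u\in H^1_\loc(M)$ and all compactly supported $v\in H^1(M)$. The integrals over $O$ on the two sides agree. Removing them and undoing the pullback gives \eqref{gauge}. Since $\Gamma\subset\overline O$, we have $\Phi=\id$ and $g=g^\dagger=1$ on $\Gamma$.

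Suppose finally that $A_1,A_2$ are symmetric, and return to the pulled-back coefficients. Insert $u=\varphi e^{\i t\xi\cdot x}$ and $v=\varphi e^{-\i t\xi\cdot x}$, with $\varphi\in C_c^\infty(M)$, in the complex bilinear extension of \eqref{local_gauge}. Comparing the coefficients of $t^2$ and $t$ gives
\begin{equation}\label{coefficients}
A_1=gg^\dagger A_2,\qquad b_1-c_1=A_1\nabla\log(g/g^\dagger)+gg^\dagger(b_2-c_2).
\end{equation}
Thus $\log(gg^\dagger)$ is bounded and $\log(g/g^\dagger)\in W^{1,2p}(M)\subset L^\infty(M)$. So $g$ and $g^\dagger$ are bounded above and away from zero. For $\varphi\in C_c^\infty(\Omega_1\cup\Gamma)$, with the forms taken over $\Omega_1$, we have
$$
a_2(g,g\varphi^2)=a_1\big(1,(g/g^\dagger)\varphi^2\big)\leq C\|\varphi\|_{H^1(\Omega_1)}^2.
$$
Ellipticity, Young's inequality and the Sobolev embedding now yield
$$
\|\varphi\nabla g\|_{L^2(\Omega_1)}\leq C\|\varphi\|_{H^1(\Omega_1)}.
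$$
Hence $g$, $g^\dagger$ and their reciprocals are bounded multipliers of $H^1_\Gamma(\Omega_1)$. Composition with $\Phi^{-1}$ is an isomorphism onto $H^1_\Gamma(\Omega_2)$, and all these maps preserve traces on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main_cor}]
Here both complex structures are standard on $M_j$. So $\Phi$ is holomorphic on $M_1$ in the usual sense and equals the identity on $O$. Thus $\Phi=\id$ and $\Omega_1=\Omega_2$. By \eqref{coefficients}, $g=g^\dagger=(\gamma_1/\gamma_2)^{1/2}$. Taking $u=1$ in \eqref{local_gauge} gives
\begin{equation}\label{g_eq}
-\Div(\gamma_2\nabla g)=\omega^2\big(\kappa_2g-\kappa_1/g\big)\qquad\text{in }M,
\end{equation}
where $\gamma_j=1$ and $\kappa_j=0$ on $O$.

If $\gamma_1=\gamma_2$, then $g=1$, and \eqref{g_eq} gives $\kappa_1=\kappa_2$. If $\kappa_1=\kappa_2$, then $g-1$ solves an admissible equation with potential $-\omega^2\kappa_1(1+1/g)$ and vanishes on $O$. Unique continuation gives $g=1$, which proves (1).

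The function $g$ does not depend on $\omega$. If \eqref{g_eq} holds at two frequencies, both of its sides must vanish. Unique continuation again gives $g=1$, and (2) follows.
\end{proof}

\end{document}
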